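\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\BD}{\mathbb D}
\newcommand{\CC}{\mathcal C}
\newcommand{\CS}{\mathcal S}
\newcommand{\CL}{\mathcal L}
\newcommand{\prob}{\mathbf P}
\newcommand{\ev}{\mathbf E}
\newcommand{\var}{\mathbf{Var}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Sharp variance bounds and convergence for the isoperimetric constant of the supercritical percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\phi(n)$ be the Cheeger constant of the giant component of supercritical bond percolation on $\Z^d/n\Z^d$. We prove that the variance of $\phi(n)$ is $O(1/(n^{d+1}\log n))$ for every $d\ge2$, and that this is its exact order when $d\ge4$ and the percolation parameter is close to one. We also prove Benjamini's conjecture that $n\phi(n)$ converges, in every dimension, both on the torus and on the cube.
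\end{abstract}

\section{Introduction}

Fix $d\ge2$ and $p_c(\Z^d)<p\le1$, and declare each edge of the torus $\Z^d/n\Z^d$ open with probability $p$, independently. We write $\om$ for the configuration and $\CC=\CC(\om)$ for its largest open cluster, with ties broken by a fixed rule. The density of the infinite cluster in $\Z^d$ is $\theta$. For a set of vertices $X$, let $\partial X$ be the set of all edges, open or closed, with exactly one endpoint in $X$. For a set of edges $F$, let $\om(F)$ be the number of open edges in $F$.

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$ and $p$, and $n$ is large. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-K})$ for every $K$.

\begin{defn}
For $A\subset\CC$ put $N(A)=\min\{|A|,|\CC\setminus A|\}$. The Cheeger constant of $\CC$ is
\[
\phi=\phi(n)=\min_{\emptyset\ne A\subsetneq\CC}\frac{\om(\partial A)}{N(A)},
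\]
and $\phi=0$ if $\CC$ is a single vertex. We write $\phi^{\square}(n)$ for the same quantity when the torus is replaced by the cube $\{0,\dots,n-1\}^d$.
\end{defn}

The Cheeger constant is of order $1/n$ by the work of Benjamini and Mossel \cite{BM} and of Mathieu and Remy \cite{MR}; see also \cite{Pete,BBHK}. The best bound on its fluctuations that we know of is due to Procaccia and Rosenthal.

\begin{thm}[\cite{PR}]
There is a constant $C$ such that $\var(\phi(n))\le Cn^{-d}$.
\end{thm}

Their bound was motivated by the following conjecture of Benjamini, stated for the torus in \cite{PR} and for the cube in \cite{BLPR,Gold3}.

\begin{conj}\label{conj}
The sequences $n\phi(n)$ and $n\phi^\square(n)$ converge almost surely to positive constants.
\end{conj}

Convergence is known for a modified Cheeger constant, which also counts open edges leaving the cube. This was proved by Biskup, Louidor, Procaccia and Rosenthal \cite{BLPR} for $d=2$ and by Gold \cite{Gold3} for $d\ge3$. Gold \cite{Gold2} also settled the case of $\phi^\square$ for $d=2$. To our knowledge the other cases were open. Our main result concerns the variance.

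\begin{thm}\label{thm:main}
\begin{enumerate}
\item[(i)] For every $d\ge2$ and $p>p_c(\Z^d)$,
\[
\var(\phi(n))\le\frac{C}{n^{d+1}\log n}.
\]
\item[(ii)] For every $d\ge4$ there is $p_0<1$ such that, for $p_0<p<1$ and all large $n$,
\[
\var(\phi(n))\ge\frac{c}{n^{d+1}\log n}.
\]
\end{enumerate}
\end{thm}

We do not determine the order of the variance outside the range of (ii). For $d=2,3$ minimal surfaces are expected to be rough, and we expect the variance to be smaller by a power of $n$. Our second result holds for all parameters.

\begin{thm}\label{thm:limit}
Conjecture \ref{conj} holds for every $d\ge2$ and $p>p_c(\Z^d)$, under any coupling of the configurations for different $n$. The limits are given by \eqref{eq:lambda}.
\end{thm}

The conjecture for the cube is often stated for the largest component of the intersection of the infinite cluster with $[-n,n]^d$. This is w.o.p.\ the largest cluster of that cube, so the theorem covers this formulation as well.

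As in \cite{PR}, the upper bound uses Talagrand's inequality \cite{Tal94}, which was applied to first passage percolation in \cite{BKS}. The gain comes from showing that only $O(n^{d-1})$ closed edges have a substantial effect on $\phi$. This is an estimate of the kind proved by Pete \cite{Pete} and Zhang \cite{Zhang}. Dembin and Garban \cite{DG} obtained the corresponding upper bound for minimal cutsets with positive weights, and pointed out that on a torus the logarithm comes from transitivity.

For the lower bound we show that optimal cuts are essentially flat, and then change the measure, in the spirit of \cite{Cha}. Localization of disordered interfaces for $d\ge4$ was proved by Bovier and K\"ulske \cite{BK} for a solid-on-solid model, and by Bassan, Gilboa and Peled \cite{BGP} for nonatomic weights bounded away from zero. These results do not cover percolation, so we prove the weak form that we need. We borrow Dobrushin's walls \cite{Dob}, the shifts of the disorder from \cite{BGP}, which adapt an idea of Ding and Zhuang \cite{DZ}, and the coarse graining of \cite{FFS}. Theorem \ref{thm:limit} uses the cell formula of stochastic homogenization and its dual \cite{JKO}; see \cite{BP,CT} for related limit theorems for cuts and flows.

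\section{The Cheeger constant}\label{sec:upper}

Up to the proof of Theorem \ref{thm:main}(i), the underlying graph may be the torus or the cube, and $\phi$ denotes the Cheeger constant in either case. We use the isoperimetric inequality of \cite{BL}: in a $k$-dimensional cube or torus, a set $U$ containing at most half of the vertices satisfies
\begin{equation}\label{eq:iso}
|\partial U|\ge c(k)|U|^{1-1/k}.
\end{equation}

\begin{defn}
A set $A\subset\CC$ is \emph{optimal} if it attains the minimum defining $\phi$, and each of $A$ and $\CC\setminus A$ is connected by open edges. A \emph{filling} of $A$ is a union $X$ of $A$ and some open clusters other than $\CC$. Thus $X\cap\CC=A$, and $\partial X$ and $\partial A$ have the same open edges.
\end{defn}

Optimal sets exist when $|\CC|>1$. Indeed, take a minimizer with the least $\om(\partial A)$. If it, or its complement in $\CC$, split into two parts with no open edge between them, then both parts would be minimizers, because $N$ is subadditive. Both would have fewer open boundary edges, a contradiction.

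\begin{defn}
Put $R=(\log n)^{3d}$. Given $c_1,\dots,c_5>0$, let $H_n$ be the intersection of the events
\begin{align*}
H_n^1&=\{|\CC|\ge c_1n^d\text{ and every other cluster has at most $R$ vertices}\},\\
H_n^2&=\{c_2/n\le\phi\le c_3/n\},\\
H_n^3&=\{\text{every optimal $A$ has $N(A)\ge c_4n^d$ and a filling $X$ with $|\partial X|\le c_5n^{d-1}$}\}.
\end{align*}
\end{defn}

The first claim is deterministic, and serves for both parts of Theorem \ref{thm:main}.

\begin{clm}\label{clm:compare}
Let $\om,\om'\in H_n$, where $\om'$ is obtained from $\om$ by opening a set $F$ of $s\le n^{d/2}$ closed edges. Let $X$ be a filling of an optimal set for $\om$, and let $A'$ be optimal for $\om'$. Then
\[
\frac{|F\cap\partial A'|}{n^d}-\frac{CsR}{n^{d+1}}\le\phi(\om')-\phi(\om)\le\frac{C|F\cap\partial X|}{n^d}.
\]
\end{clm}

\begin{proof}
By $H_n^1$, the cluster $\CC(\om')$ consists of $\CC(\om)$ and at most $sR$ further vertices. Let $A=X\cap\CC(\om)$. In $\om'$, the set $X\cap\CC(\om')$ has $N\ge N(A)\ge c_4n^d$ and at most $\om(\partial A)+|F\cap\partial X|$ open boundary edges. This gives the upper bound. Testing $\phi(\om)$ with $A'\cap\CC(\om)$ gives
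\[
\phi(\om)\le\frac{\om'(\partial A')-|F\cap\partial A'|}{N(A')-sR}\le\phi(\om')\Big(1+\frac{CsR}{n^d}\Big)-\frac{|F\cap\partial A'|}{n^d},
\]
and the lower bound follows from $H_n^2$.
\end{proof}

To estimate the probability of $H_n$ we use a parity argument, as in \cite{Timar}. Two edges are \emph{linked} if they lie in a common unit square. Connectivity and components of sets of edges always refer to this relation. A set of edges is \emph{even} if every unit square contains an even number of its edges. Boundaries $\partial X$ are even, and so are their components. In a cube, every even set is a boundary. In a torus, an even set meets parallel coordinate circles with the same parity, and it is a boundary exactly when all these parities vanish.

\begin{lem}\label{lem:parity}
If $X$ and its complement are nonempty and connected, then $\partial X$ has at most $d+1$ components. If it has more than one, each has at least $n^{d-1}$ edges.
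\end{lem}

\begin{proof}
No nonempty proper subset of $\partial X$ is a boundary. This settles the case of the cube. On the torus, it shows that the parity vectors in $(\Z/2\Z)^d$ of any proper subfamily of the components are linearly independent. A component with a nonzero parity vector meets $n^{d-1}$ disjoint circles.
\end{proof}

\begin{clm}\label{clm:H}
For suitable $c_1,\dots,c_5$, the event $H_n$ holds w.o.p. One can take $c_3$ to be any number larger than $4/\theta$.
\end{clm}

\begin{proof}
Lemma \ref{lem:density} in the Appendix gives $H_n^1$. It also shows that a slab of $\lfloor n/2\rfloor$ layers cuts out a set with $N=(\theta/2+o(1))n^d$. Hence $n\phi\le4/\theta+o(1)$.

Let $L$ be the constant of Lemma \ref{lem:net}, and let $A$ be optimal. Call $A$, $\CC\setminus A$ and the other clusters of diameter at least $L$ \emph{pieces}. Assign every vertex to the nearest piece in the lattice graph distance, breaking ties by a fixed order on the pieces. The resulting cells are connected, since a shortest path from a vertex to its piece stays in its cell. Take a spanning tree of the adjacency graph of the cells, and delete an edge on the path between the cells of $A$ and $\CC\setminus A$. Let $X_0$ be the union of the cells on the side of $A$. Then $X_0\cap\CC=A$, and both $X_0$ and its complement are connected.

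We use the net, the boxes $\Lambda_r(z)$ and the good vertices of the Appendix. Mark the net points within $\ell^\infty$-distance $L$ of an endpoint of an edge of $\partial X_0$. By Lemma \ref{lem:parity} they form at most $d+1$ connected sets. So, by Lemma \ref{lem:net}, their number is at most twice the number of good marked points plus $C\log^2n$.

Let $z$ be good and marked because of the edge $\{x,y\}$. Since $\Lambda_L(z)$ meets a piece, the points $x',y'$ nearest to $x,y$ in their respective pieces are within $\ell^\infty$-distance $5dL$ of $z$. The clusters of $x'$ and $y'$ inside $\Lambda_{10dL}(z)$ have diameter at least $L$, so an open path joins $x'$ to $y'$ in that box. The two pieces are different. They must therefore be $A$ and $\CC\setminus A$, and the box contains an open edge of $\partial A$. It follows that
\[
|\partial X_0|\le C\big(\om(\partial A)+\log^2n\big).
\]
Add to $X_0$ all clusters of diameter less than $L$ that meet it. The result is a filling $X$. Every added vertex is within distance $L$ of $\partial X_0$, so $|\partial X|\le C|\partial X_0|$. By \eqref{eq:iso},
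\[
cN(A)^{1-1/d}\le|\partial X|\le C\big(\om(\partial A)+\log^2n\big)\le C\big(N(A)/n+\log^2n\big).
\]
Since $N(A)\ge1/\phi\ge cn$, the term $\log^2n$ is negligible compared with the left side. We conclude that $N(A)\ge cn^d$, $\om(\partial A)\ge cn^{d-1}$ and $|\partial X|\le Cn^{d-1}$. This gives $H_n^2$ and $H_n^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
We may assume $p<1$. Let $\om^e$ be $\om$ with the state of $e$ changed, and put $\nabla_ef(\om)=f(\om)-f(\om^e)$. The event $H_n'$ that $\om$ and all the $\om^e$ belong to $H_n$ holds w.o.p. On it, Claim \ref{clm:compare} gives $|\nabla_e\phi|\le Cn^{-d}\ind_{\{e\in\partial X\}}+CRn^{-d-1}$ for closed $e$, where $X$ is a filling provided by $H_n^3$. Hence
\begin{equation}\label{eq:sums}
\sum_{e\text{ closed}}|\nabla_e\phi|^2\le Cn^{-d-1},\qquad\sum_{e\text{ closed}}|\nabla_e\phi|\le\frac{CR}{n}\qquad\text{on }H_n'.
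\end{equation}
On the torus, $H_n'$ is translation invariant and no ties between largest clusters occur on it. Moreover $|\nabla_e\phi|$ does not depend on $\om(e)$, and $0\le\phi\le2d$. Averaging over the translates of $e$, we obtain
\[
\|\nabla_e\phi\|_2^2\le Cn^{-2d-1},\qquad\|\nabla_e\phi\|_1\le CRn^{-d-1}.
\]
Talagrand's inequality \cite[Theorem 1.5]{Tal94} states that
\[
\var(\phi)\le C\sum_e\frac{\|\nabla_e\phi\|_2^2}{1+\log(\|\nabla_e\phi\|_2/\|\nabla_e\phi\|_1)}.
\]
If $\|\nabla_e\phi\|_2\le n^{-d-3/4}$, the term of $e$ is at most $n^{-2d-3/2}$. Otherwise the ratio of the norms is at least $n^{1/5}$, and the term is at most $Cn^{-2d-1}/\log n$. There are $dn^d$ terms.
\end{proof}

We record a consequence of \eqref{eq:sums} which also holds on the cube. The Efron--Stein inequality $\var(f)\le C\,\ev\sum_{e\text{ closed}}|\nabla_ef|^2$ gives $\var(\phi)\le Cn^{-d-1}$. Apply it again to $f=(\phi-\ev\phi)^2$, for which $|\nabla_ef|\le2|\phi-\ev\phi||\nabla_e\phi|+|\nabla_e\phi|^2$. This gives $\var(f)\le Cn^{-2d-2}$, and so
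\begin{equation}\label{eq:fourth}
\ev\big[(n\phi-\ev[n\phi])^4\big]\le Cn^{2-2d}.
\end{equation}

\section{The lower bound}

In this section we work on the torus, and $m=d-1\ge3$. A \emph{sheet} is one of the $dn$ sets of edges $\{\{x,x+e_i\}:x_i=t\}$. Each sheet has $n^m$ edges. The geometric input is the following claim.

\begin{clm}\label{clm:sheet}
If $p$ is close enough to $1$, then w.o.p.\ for every optimal $A$ some sheet contains at least $c_0n^m$ open edges of $\partial A$, where $c_0=c_0(d)>0$.
\end{clm}

Until the end of its proof, $c$ and $C$ depend only on $d$. We will choose a small $\ep=\ep(d)$, and then take $p$ close to $1$ in terms of $\ep$. In particular we assume $\theta\ge1-\ep$.

\subsection{Cuts in a cylinder}

Let $\BB=\Z^m/n\Z^m$ and let $\eta$ be percolation with parameter $p$ on $\BB\times\Z$. We call the last coordinate the height. A union bound over connected sets of edges shows that, for $p$ close to $1$, w.o.p.
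\begin{equation}\label{eq:peierls}
\text{every connected set of at least $\log^2n$ edges has at most a fraction $\ep$ closed.}
\end{equation}
This holds both on the torus and in the part of the cylinder with heights in $[-2n^d,2n^d]$.

We also use Talagrand's concentration inequality for convex Lipschitz functions \cite{Tal95}, in the following form. If $Y=\min_F(a_F+\eta(F))$, where $F$ runs over a finite family of sets of at most $M$ edges and the $a_F$ are constants, then
\begin{equation}\label{eq:conc}
\prob(|Y-\operatorname{med}Y|>t)\le4e^{-t^2/(4M)}.
\end{equation}

Put $Z_t=\BB\times(-\infty,t]$. A \emph{cut} is a set $S$ with $Z_{-T}\subset S\subset Z_T$ for some $T$. Let $\CS(T)$ be the family of those cuts that satisfy these inclusions and $|\partial S|\le2n^m$. A cut is \emph{regular} if every component of $\partial S$ has at least $\log^2n$ edges.

Let $S\in\CS(T)$. A component of $\partial S$ is even and misses all high horizontal circles. It is therefore the boundary of a finite set or of a cut, and $\ind_S$ is the sum modulo $2$ of the indicators of these sets. An odd number of them are cuts, and every cut has at least $n^m$ boundary edges. So exactly one is a cut. We denote it by $S^\circ$; it belongs to $\CS(T)$ and has a connected boundary.

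Let $\mu\le n^m$ be a median of $\min\{\eta(\partial S):S\in\CS(n^d)\}$. If $S\in\CS(2n^d)$, then $\partial S^\circ$ spans at most $2n^m+1$ heights, so $S^\circ$ is a translate by at most $2n^d$ of a member of $\CS(n^d)$. By \eqref{eq:conc} and a union bound, w.o.p.
\begin{equation}\label{eq:ground}
\Delta(S):=\eta(\partial S)-\mu+2n^{m-1}\ge n^{m-1}\qquad\text{for all }S\in\CS(2n^d).
\end{equation}

\begin{defn}
For a cut $S$ and $x\in\BB$, let $S_x=\{t:(x,t)\in S\}$, and let $w(x)+1$ be the number of edges of $\partial S$ with an endpoint in the column $\{x\}\times\Z$. Put $w(G)=\sum_{x\in G}w(x)$. A \emph{wall} is a connected component of $\{w>0\}$. A set $G\subset\BB$ is \emph{saturated} if it is connected and contains every wall that it meets. Finally, $\partial_GS$ is the set of edges $\{z,z+e_i\}\in\partial S$ with $z\in G\times\Z$.
\end{defn}

Every column contains a vertical edge of $\partial S$, so $w\ge0$. If $w(x)=0$, then $S_x$ is a half-line and $S_y=S_x$ for all neighbors $y$ of $x$. A horizontal edge of $\partial S$ lies above a single wall. Consequently
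\begin{equation}\label{eq:area}
|\partial_GS|\le|G|+w(G)\ \text{ for all }G,\qquad|\partial_GS|\ge|G|+w(G)/2\ \text{ for saturated }G.
\end{equation}

\begin{lem}\label{lem:sat}
If $S$ is regular, $G$ is saturated and $|G|\ge n$, then every component of $\partial_GS$ has at least $\log^2n$ edges.
\end{lem}

\begin{proof}
Let $K$ be a component. For adjacent $x,y\in G$, every square of $\{x,y\}\times\Z$ contains an even number of edges of $K$. So the parity of the number of vertical edges of $K$ above $x$ is the same for all $x\in G$. If it is odd, then $|K|\ge n$.

If it is even, we show that $K$ is a component of $\partial S$. Otherwise some $e\in K$ is linked to an edge $e'\in\partial S\setminus\partial_GS$. They are opposite sides of a square, with endpoints above adjacent sites $x\in G$ and $y\notin G$ respectively. One of $w(x),w(y)$ vanishes. Hence $e$ and $e'$ are vertical and $S_x=S_y$ is a half-line. But then $e$ is the only vertical edge of $\partial S$ above $x$, and the parity is odd.
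\end{proof}

The next lemma is the main step. It shows that a cut whose walls are dense along a connected set has a large value of $\Delta$.

\begin{lem}\label{lem:walls}
If $\ep$ is small enough, the following holds w.o.p. Let $S\in\CS(n^d)$ be regular, and let $\Gamma_0\subset\BB$ be a connected set which contains the $m$ coordinate circles through $0$ and satisfies $w(\Gamma_0)\ge|\Gamma_0|/3$. Then $w(\Gamma_0)\le24\Delta(S)$.
\end{lem}

\begin{proof}
Let $\Gamma$ be a largest connected superset of $\Gamma_0$ with $w(\Gamma)\ge|\Gamma|/3$, and put $k=|\Gamma|\ge n$. By maximality $\Gamma$ is saturated, and
\begin{equation}\label{eq:max}
w(\Gamma')<|\Gamma'|/3\qquad\text{for every connected }\Gamma'\supsetneq\Gamma.
\end{equation}
Also $w(\Gamma)\le2k$. This follows from \eqref{eq:max} if $\Gamma\ne\BB$, and from \eqref{eq:area} if $\Gamma=\BB$. It suffices to prove $k\le12\Delta(S)$.

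\emph{Step 1: flattening $S$ above $\Gamma$.} Let $h(x)=|S_x\cap(0,\infty)|-|(-\infty,0]\setminus S_x|$. For adjacent $x,y$, the difference $|h(y)-h(x)|$ is at most the number of edges of $\partial S$ between their columns. Put $\alpha(x,y)=h(y)-h(x)$ if $x,y\in\Gamma$, and $\alpha(x,y)=0$ otherwise.

In a square of $\BB$, all edges along which $h$ changes lie in one wall. So on that square $\alpha$ is either zero or the gradient of $h$. On the coordinate circles through $0$ it is the gradient of $h$. Thus $\alpha$ sums to zero along every cycle, and it is the gradient of a function $\tau:\BB\to\Z$. We normalize $\tau$ so that $0$ is both a value and a median of $\tau$. Its total variation is at most $w(\Gamma)/2\le k$.

The function $h-\tau$ equals a constant $h_0$ on $\Gamma$. Define a cut $S'$ by $S'_x=(-\infty,h_0]$ for $x\in\Gamma$ and $S'_x=S_x-\tau(x)$ for $x\notin\Gamma$. If $y\notin\Gamma$ is adjacent to $x\in\Gamma$, then $S_y=S_x$ is a half-line and $\tau(y)=\tau(x)$, so $S'_y=(-\infty,h_0]$. Therefore $\partial_{\{x\}}S'$ is a single edge for $x\in\Gamma$, and is the translate of $\partial_{\{x\}}S$ by $-\tau(x)e_d$ for $x\notin\Gamma$. In particular $S'\in\CS(2n^d)$.

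For any $\sigma:\BB\to\Z$, define $\eta^\sigma(e)=\eta(e+\sigma(x)e_d)$ when $e=\{z,z+e_i\}$ and $z$ lies above $x$. For fixed $\sigma$, the configuration $\eta^\sigma$ has the law of $\eta$. We have shown that
\begin{equation}\label{eq:shift}
\eta^\tau(\partial_{\{x\}}S')=\eta(\partial_{\{x\}}S)\qquad\text{for }x\notin\Gamma.
\end{equation}

\emph{Step 2: coarse graining $\tau$.} For $0\le i\le J=\lfloor\log_2n\rfloor$, divide $[0,n)$ into consecutive intervals of length $2^i$, the last of which absorbs the remainder. Their products are the \emph{$i$-boxes} of $\BB$. These partitions are nested, and an $(i+1)$-box is the parent of at most $3^m$ $i$-boxes. On each $i$-box let $\tau_i$ be an integer median of $\tau$, with $\tau_0=\tau$ and $\tau_J=0$. Put $\delta_i=\tau_i-\tau_{i+1}$, and let $D_i$ be its support.

The $\ell^1$ Poincar\'e inequality in each box gives $\sum_x|\tau-\tau_i|\le C2^ik$, and hence $\sum_x|\delta_i|\le C2^ik$. So $\delta_i$ is a sum of at most
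\[
b_i=\lfloor Ck2^{-i(m-1)}\rfloor\le C4^{-i}k
\]
signed indicators of $i$-boxes in $D_i$. The last inequality uses $m\ge3$. The parent of each such box meets $\Gamma$, because $\tau$ is not constant on it. The union of $\Gamma$ and these parents is connected and has at most $C2^ik$ sites. By \eqref{eq:area}, \eqref{eq:max} and $w(\Gamma)\le2k$,
\begin{equation}\label{eq:layering}
|D_i|\le|\partial_{D_i}S'|\le|\partial_{D_i}S|\le M_i:=C2^ik.
\end{equation}

We count the functions $\delta_i$ that can arise for a given $k$, over all $S$ and $\Gamma_0$. A walk of at most $2k$ steps from $0$ covers $\Gamma$. So $\delta_i$ is specified by a sequence of $b_i$ sites whose increments, starting from $0$, have total $\ell^1$-norm at most $2k$, together with a child of the $(i+1)$-box of each site and a coefficient in $\{0,\pm1\}$. There are at most
\[
C^{b_i}\binom{2k+mb_i}{mb_i}\le\exp\big(C(i+1)4^{-i}k\big)
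\]
choices. Multiplying over levels, a bound of the same form holds for the number of possible tails $(\delta_l)_{l\ge i}$.

\emph{Step 3: undoing the shift on large scales.} Fix $k$, $i$ and a possible tail. These data determine $\tau_i$, $\tau_{i+1}$ and the function
\[
Y_i(\zeta)=\min\{\zeta(\partial U):U\in\CS(2n^d),\ |\partial_{D_l}U|\le M_l\text{ for all }i\le l<J\}.
\]
The family in this minimum contains $Z_0$. Condition on the edges $\{z,z+e_j\}$ with $z\notin D_i\times\Z$. Then $\eta^{\tau_i}$ and $\eta^{\tau_{i+1}}$ agree on those edges and have the same conditional law. Applying \eqref{eq:conc} to both gives
\[
\prob\big(|Y_i(\eta^{\tau_i})-Y_i(\eta^{\tau_{i+1}})|>2^{-i/4}k\big)\le8\exp(-c2^{-3i/2}k).
\]
Choose $i_0=i_0(d)$ so large that $\sum_{i\ge i_0}2^{-i/4}\le1/24$, and that for $i\ge i_0$ the logarithm of the number of tails is at most half of $c2^{-3i/2}k$. If $b_i=0$, then $\tau_i=\tau_{i+1}$. Otherwise $4^i\le Ck$, so $2^{-3i/2}k\ge cn^{1/4}$. A union bound shows that w.o.p.\ the difference above is at most $2^{-i/4}k$ for all $n\le k\le n^m$, all $i\ge i_0$ and all possible tails.

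We apply this to the tails of $\tau$. By \eqref{eq:layering}, $S'$ competes in the definition of $Y_{i_0}$. Since $Y_i\ge Y_{i+1}$ and $\tau_J=0$, \eqref{eq:ground} gives
\begin{equation}\label{eq:chain}
\eta^{\tau_{i_0}}(\partial S')\ge Y_{i_0}(\eta^{\tau_{i_0}})\ge Y_J(\eta)-\frac k{24}\ge\mu-n^{m-1}-\frac k{24}.
\end{equation}

\emph{Step 4: small scales.} Let $G_0$ be the union of the $i_0$-boxes that meet $\Gamma$, and let $G$ be the union of $G_0$ and the walls that meet it. Then $G$ is saturated and $|G|\le|G_0|+w(G)$, so $|G|\le Ck$ by \eqref{eq:max}. It follows that $|\partial_GS|\le Ck$. By Lemma \ref{lem:sat} and \eqref{eq:peierls}, at most $C\ep k$ edges of $\partial_GS$ are closed. Outside $G$ we have $\tau_{i_0}=\tau$. Using \eqref{eq:shift} and \eqref{eq:area},
\begin{align*}
\eta^{\tau_{i_0}}(\partial S')&\le\eta(\partial S)-\eta(\partial_GS)+|\partial_GS'|\\
&\le\eta(\partial S)+C\ep k-(|\partial_\Gamma S|-k)\le\eta(\partial S)+C\ep k-k/6.
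\end{align*}
Take $\ep$ with $C\ep\le1/24$. Comparison with \eqref{eq:chain} gives $k/12\le\Delta(S)$.
\end{proof}

For a set $S$ in the cylinder or in the torus, let $S^t\subset\BB$ be its slice at height $t$. Put $P_t=|\partial S^t|$, the boundary being taken in $\BB$, and $v_t=\min\{|S^t|,n^m-|S^t|\}$.

\begin{lem}\label{lem:flat}
W.o.p.\ every regular $S\in\CS(n^d)$ satisfies:
\begin{enumerate}
\item[(a)] $\sum_{t:\,P_t\le r^{m-1}}v_t\le C(n^m+r\Delta(S))$ for every $r\ge1$;
\item[(b)] $|S\triangle Z_t|\le Cn\Delta(S)$ for some $|t|\le n^d$.
\end{enumerate}
\end{lem}

\begin{proof}
For an integer $\ell\ge1$, let $w_\ell$ be the sum of $w(W)$ over the walls $W$ with $w(W)\ge\ell$. Let $\Gamma_0$ consist of these walls, the coordinate circles through $0$, the hyperplanes $\{x_1=j\ell\}$ with $0\le j\ell<n$, and a segment of at most $\ell$ sites from each of these walls to a hyperplane. It is connected, and $|\Gamma_0|\le2w_\ell+n^m/\ell+2n^{m-1}$. So either $w_\ell\le n^m/\ell+2n^{m-1}$ or Lemma \ref{lem:walls} applies. In both cases
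\begin{equation}\label{eq:well}
w_\ell\le C(\Delta(S)+n^m/\ell).
\end{equation}

Now regard $\BB$ as a cube by discarding the edges that wrap around. The edges of $\partial S^t$ lying in a given wall $W$ form an even set, of size $P_{t,W}$ say. This set is the boundary of some $U_{t,W}$ with $|U_{t,W}|\le n^m/2$. Modulo $2$, the function $\ind_{S^t}+\sum_W\ind_{U_{t,W}}$ is constant. By \eqref{eq:iso},
\[
v_t\le\sum_W|U_{t,W}|\le C\sum_WP_{t,W}\min\{P_{t,W}^{1/(m-1)},n\}.
\]
Since $\sum_tP_{t,W}\le w(W)$, the sum in (a) is at most
\[
C\sum_Ww(W)\min\{w(W)^{1/(m-1)},r\}\le C\sum_{1\le2^j\le r}2^jw_{2^{j(m-1)}}\le C(r\Delta(S)+n^m),
\]
by \eqref{eq:well} and $m\ge3$. The same computation with $r=n$ bounds the sum over all $t$, and gives $\sum_tv_t\le Cn\Delta(S)$.

Call a slice full if it has more than $0.9n^m$ sites, and empty if it has fewer than $0.1n^m$. An empty slice below a full one would force three vertical boundary edges in each of $0.8n^m$ columns, contradicting $|\partial S|\le2n^m$. So if $t$ is the height of the highest full slice, then $|S\triangle Z_t|\le10\sum_uv_u$. This proves (b).
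\end{proof}

\subsection{Back to the torus}

Any $n$ consecutive layers of $\om$ can be completed by independent edges to a copy of $\eta$. W.o.p.\ the conclusions above hold for all $n$ of these copies.

\begin{lem}\label{lem:competitor}
W.o.p.\ every optimal $A$ satisfies $\om(\partial A)\le2\mu+Cn^{m-1}$.
\end{lem}

\begin{proof}
With probability at least $1/3$, Lemma \ref{lem:flat} holds and some $S\in\CS(n^d)$ has $\eta(\partial S)\le\mu$. Replacing $S$ by $S^\circ$, we may assume that it is regular. Then $|S\triangle Z_t|\le C_1n^m$ for some $|t|\le n^d$, where $C_1=C_1(d)$.

Put $\ell=\lfloor n/10\rfloor$. There are $t_-\in(t-\ell,t]$ and $t_+\in(t,t+\ell]$ such that $|\BB\setminus S^{t_-}|$ and $|S^{t_+}|$ are at most $Cn^{m-1}$. The cut $(S\cap Z_{t_+})\cup Z_{t_-}$ has at most $Cn^{m-1}$ boundary edges outside $\partial S$, and belongs to the family
\[
\mathcal U_t=\{U:Z_{t-\ell}\subset U\subset Z_{t+\ell},\ |\partial U|\le3n^m,\ |U\triangle Z_t|\le C_1n^m\}.
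\]
The variables $V_t=\min_{U\in\mathcal U_t}\eta(\partial U)$ are identically distributed, so $\prob(V_0\le\mu+Cn^{m-1})\ge cn^{-d}$. By \eqref{eq:conc}, after increasing $C$, this event holds w.o.p. Thus w.o.p.\ $V_t\le\mu+Cn^{m-1}$ for all $0\le t<n$, where $V_t$ is now computed from $\om$.

Choose $t$ so that the layers $1,\dots,t$ contain $|\CC|/2$ vertices of $\CC$, up to an error $n^m$. By Lemma \ref{lem:density}, $t=(1/2+o(1))n$. If $U_0,U_t$ attain $V_0,V_t$, then $U_t\setminus U_0$ embeds in the torus. Its intersection with $\CC$ has $N\ge|\CC|/2-Cn^m$ and at most $2\mu+Cn^{m-1}$ open boundary edges. Hence
\[
\om(\partial A)\le\phi|\CC|/2\le(2\mu+Cn^{m-1})(1+C/n)\le2\mu+Cn^{m-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim \ref{clm:sheet}]
Let $A$ be optimal. Repeat the construction of $X_0$ in the proof of Claim \ref{clm:H}, using all clusters other than $\CC$ as pieces along with $A$ and $\CC\setminus A$. We obtain a filling $X$ such that $X$ and its complement are connected. By Lemma \ref{lem:parity} and Claim \ref{clm:H}, every component of $\partial X$ has at least $\log^2n$ edges. Let $\beta=n^{-d}\min\{|X|,n^d-|X|\}$. Then \eqref{eq:peierls} and $n\phi\le4/\theta+o(1)$ give
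\begin{equation}\label{eq:Xarea}
|\partial X|\le\frac{\phi N(A)}{1-\ep}\le4(1+3\ep)\beta n^m.
\end{equation}

\emph{Step 1: $X$ is close to a slab.} Give the torus the uniform measure, and let $\ind_X=\sum_{I\subset\{1,\dots,d\}}f_I$ be the orthogonal Hoeffding decomposition, in which $f_I$ depends on the coordinates in $I$. The sum $\sum_{I\ni i}\|f_I\|_2^2$ is the average variance of $\ind_X$ along the circles in direction $i$. On a circle where $\ind_X$ is not constant, the variance is at most $1/4$ and there are at least two boundary edges. Therefore
\[
\beta(1-\beta)=\sum_{I\ne\emptyset}\|f_I\|_2^2\le\sum_I|I|\,\|f_I\|_2^2\le\frac{|\partial X|}{8n^m}\le\frac{(1+3\ep)\beta}2.
\]
Thus $\beta\ge1/2-3\ep/2$ and $\sum_{|I|\ge2}\|f_I\|_2^2\le\ep$. After relabeling the axes, $\|f_{\{d\}}\|_2^2\ge1/(8d)$. On a vertical circle where $\ind_X$ is constant, the function $\sum_{|I|\ge2}f_I$ has mean square at least $\|f_{\{d\}}\|_2^2$. So such circles form a fraction at most $8d\ep$ of all vertical circles, and $\partial X$ has at least $2(1-8d\ep)n^m$ vertical edges. By \eqref{eq:Xarea}, the slices of $X$ satisfy $\sum_tP_t\le C\ep n^m$.

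\emph{Step 2: splitting $\partial X$ into two cuts.} Define $r$ by $r^{m-1}=\sqrt\ep\,n^{m-1}$, and call a height $t$ \emph{quiet} if $P_t\le r^{m-1}$. All but $C\sqrt\ep\,n$ heights are quiet, and these have $v_t\le C\sqrt\ep\,n^m$ by \eqref{eq:iso}. Since $\beta$ is close to $1/2$, at least $n/3$ quiet heights have $|X^t|=v_t$, and at least $n/3$ have $|X^t|=n^m-v_t$. Let $a$ minimize $v_t$ among the former and $b$ among the latter, with representatives $0\le b<n$ and $b<a<b+n$. Extend $X$ periodically, and set
\[
S_1=Z_b\cup(X\cap Z_{a-1}),\qquad S_2=Z_a\cup(Z_{b+n-1}\setminus X).
\]
Their boundaries are disjoint, and lie in the copy of $\eta$ that starts at height $b$. Together they contain at most $2(v_a+v_b)$ edges outside $\partial X$. Thus $|\partial S_1|+|\partial S_2|\le3n^m$, and $S_1,S_2\in\CS(n^d)$.

Delete from $\partial S_1$ and $\partial S_2$ the components with fewer than $\log^2n$ edges. These bound finite sets, so what remains are the boundaries of regular cuts $S_1',S_2'$. A deleted component is not a component of $\partial X$, so it comes within distance one of height $b$, $a$ or $b+n$. Hence, at all but $O(\log^2n)$ heights in $[b,b+n)$, one of $S_1',S_2'$ has the same values of $P_t$ and $v_t$ as $X$. Write $\Delta=\Delta(S_1')+\Delta(S_2')$. Lemma \ref{lem:flat}(a) and Lemma \ref{lem:competitor} give
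\[
\frac n4(v_a+v_b)\le C(n^m+r\Delta),\qquad\Delta\le Cn^{m-1}+2(v_a+v_b).
\]
The constants do not depend on $\ep$, and $r/n\to0$ as $\ep\to0$. So for small $\ep$ both $v_a+v_b$ and $\Delta$ are at most $Cn^{m-1}$.

\emph{Step 3: finding the sheet.} By \eqref{eq:ground} and Lemma \ref{lem:flat}(b), $|S_1'\triangle Z_t|\le C_2n^m$ for some $t$ and some integer $C_2=C_2(d)$. At least half of the columns therefore contain a vertical edge of $\partial S_1'$ within distance $2C_2+1$ of height $t$. Of these edges, at most $Cn^{m-1}$ are outside $\partial X$, and at most $\ep|\partial X|\le3\ep n^m$ are closed edges of $\partial X$. This leaves at least $n^m/4$ open edges of $\partial A$ in a bounded number of sheets.
\end{proof}

Constants may now depend on $p$ again.

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Put $q=1-p$ and
\[
M=n^m,\qquad s=\big\lfloor\sqrt{M/\log n}\big\rfloor,\qquad\delta=\frac{c_0s}{5n^d},\qquad\pi=\prob(|\phi-\ev\phi|\ge\delta).
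\]
Since $\var(\phi)\ge\pi\delta^2$, it is enough to show that $\pi\ge c$.

For each sheet $\CL$ we define two laws on pairs $\om\le\om'$. Under $Q_\CL^\downarrow$, we sample $\om'$ from $\prob$ and close a uniformly chosen set $F$ of $s$ open edges of $\CL$. Under $Q_\CL^\uparrow$, we sample $\om$ from $\prob$ and open a uniformly chosen set $F$ of $s$ closed edges of $\CL$. If there are not enough such edges, we change nothing.

Call $\om'$ \emph{balanced} if $|\om'(\CL)-pM|\le\sqrt{M\log n}$ for all sheets. By Hoeffding's inequality this has probability $1-O(1/n)$. If $\om'$ is balanced, $K=\om'(\CL)$, and $\om$ is obtained by closing $s$ edges of $\CL$, then
\begin{equation}\label{eq:density}
\frac{Q^\downarrow_\CL(\om,\om')}{Q^\uparrow_\CL(\om,\om')}=\Big(\frac pq\Big)^s\frac{\binom{M-K+s}{s}}{\binom Ks}\le\Big(\frac{p(M-K+s)}{q(K-s)}\Big)^s\le\Big(1+C\sqrt{\frac{\log n}M}\Big)^s\le C.
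\end{equation}
Let $E$ be the set of pairs such that $\om,\om'\in H_n$, $\om'$ is balanced, $\phi(\om')<\ev\phi+\delta$ and $\phi(\om)\le\phi(\om')-2\delta$.

With probability at least $1-\pi-o(1)$, the configuration $\om'$ meets the conditions that concern it alone, and has an optimal set $A'$ and a sheet $\CL$ as in Claim \ref{clm:sheet}. Given such an $\om'$, under $Q^\downarrow_\CL$ the variable $|F\cap\partial A'|$ is hypergeometric with mean at least $c_0s$. It is thus at least $c_0s/2$ with probability $1-o(1)$. If in addition $\om\in H_n$, then Claim \ref{clm:compare} shows that the pair is in $E$. By \eqref{eq:density} and Claim \ref{clm:H}, the pairs with $\om'$ balanced and $\om\notin H_n$ have total mass $o(1)$, even after summing over the sheets. Hence
\[
\sum_\CL Q^\downarrow_\CL(E)\ge1-\pi-o(1).
\]

In the other direction, fix $\om\in H_n$ and a filling $X$ given by $H_n^3$. For the pair to be in $E$, we need $\phi(\om)<\ev\phi-\delta$, at least $qM/2$ closed edges of $\om$ in $\CL$, and, by Claim \ref{clm:compare}, $|F\cap\partial X|\ge cs$. Markov's inequality gives $Q_\CL^\uparrow(E\mid\om)\le C|\CL\cap\partial X|/M$. The sheets are disjoint and $|\partial X|\le c_5M$, so
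\[
\sum_\CL Q^\uparrow_\CL(E)\le C\pi.
\]
By \eqref{eq:density}, $1-\pi-o(1)\le C\pi$, as required.
\end{proof}

\section{The limit}

We return to general $d\ge2$ and $p>p_c(\Z^d)$. Let $\BD=\R^d/\Z^d$ for the torus and $\BD=[0,1]^d$ for the cube, and let $\phi$ denote the corresponding Cheeger constant.

For percolation on $\Z^d$, let $\sigma_x$ be the shift that moves $x$ to the origin, and put $\om_i=\om(\{0,e_i\})$. A function $u(\om)$ is \emph{local} if it depends on finitely many edges. Write $D_iu=u\circ\sigma_{e_i}-u$, and define
\[
\nu(v)=\inf_{u\text{ local}}\sum_{i=1}^d\ev\big[\om_i|v_i+D_iu|\big],\qquad v\in\R^d.
\]
This is a seminorm with $\nu(v)\le|v|_1$. We will show that $n\phi$ converges to
\begin{equation}\label{eq:lambda}
\lambda=\frac1\theta\inf\bigg\{\frac{\int_\BD\nu(\nabla g)}{\min_{a\in\R}\int_\BD|g-a|}:g\in C^\infty(\BD)\text{ nonconstant}\bigg\}.
\end{equation}

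\begin{lem}\label{lem:flow}
For every $v\in\R^d$ there are random variables $j_i(x)=J_i(\sigma_x\om)$ such that almost surely
\[
|j_i(x)|\le\om(\{x,x+e_i\}),\qquad\sum_i\big(j_i(x)-j_i(x-e_i)\big)=0,
\]
and whose mean $\xi=(\ev J_i)_{i\le d}$ satisfies $\xi\cdot v'\ge\nu(v')-2|v-v'|_1$ for all $v'$.
\end{lem}

\begin{proof}
In the seminorm $\|f\|=\sum_i\ev[\om_i|f_i|]$, the number $\nu(v)$ is the distance from $v$ to the subspace $\{Du:u\text{ local}\}$. By the Hahn--Banach theorem and $L^1$--$L^\infty$ duality, there is $J$ with $|J_i|\le\om_i$, $\ev[J\cdot v]=\nu(v)$ and $\ev[J\cdot Du]=0$ for all local $u$. The last condition says that $j$ has zero divergence. The inequality for $v'$ follows from $|\xi_i|\le1$ and $\nu(v')\le\nu(v)+|v-v'|_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
It suffices to prove that $n\phi\to\lambda$ in probability. Indeed, $\lambda>0$ then follows from Claim \ref{clm:H}, while \eqref{eq:fourth} gives $\ev[n\phi]\to\lambda$ and, by the Borel--Cantelli lemma, almost sure convergence. Below, $o(1)$ denotes terms tending to zero in probability.

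\emph{Upper bound.} Fix a smooth nonconstant $g$ and $\delta>0$. Choose a finite smooth partition of unity $(\chi_k)$ on $\BD$ and vectors $v^k$ with $|\nabla g-v^k|_1\le\delta$ on the support of $\chi_k$. Let $u_k$ be a local function attaining $\nu(v^k)$ up to $\delta$. Put
\[
f(x)=ng(x/n)+\sum_k\chi_k(x/n)\,u_k(\sigma_x\om),
\]
where on the cube we extend $\om$ by independent edges. Then
\[
f(x+e_i)-f(x)=\sum_k\chi_k(x/n)\big(\partial_ig(x/n)+D_iu_k(\sigma_x\om)\big)+O(1/n).
\]
The law of large numbers for variables with a finite range of dependence gives
\[
n^{-d}\sum_{\{x,y\}\text{ open}}|f(x)-f(y)|\le\int_\BD\nu(\nabla g)+3\delta+o(1).
\]
Applying the definition of $\phi$ to the level sets of $f$ in $\CC$, we see that the sum on the left is at least $\phi\min_a\sum_{x\in\CC}|f(x)-a|$. By Lemma \ref{lem:density}, this minimum equals $n^{d+1}(\theta\min_a\int_\BD|g-a|+o(1))$. As $g$ and $\delta$ are arbitrary, $n\phi\le\lambda+o(1)$.

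\emph{Lower bound.} On $H_n$, take an optimal $A$ and a filling $X$ with $|\partial X|\le c_5n^{d-1}$. Regarding $X$ as a subset of the torus in both cases, we have
\begin{equation}\label{eq:translate}
|X\triangle(X+z)|\le C|z|_1n^{d-1}.
\end{equation}
So for any function $\zeta$, with $\bar\zeta(x)$ its average over $x+[0,\sqrt n)^d$,
\begin{equation}\label{eq:average}
\Big|\sum_{x\in X}\zeta(x)\Big|\le\sum_x|\bar\zeta(x)|+C\|\zeta\|_\infty n^{d-1/2}.
\end{equation}
Taking $\zeta=\ind_\CC-\theta$ and using Lemma \ref{lem:density}, we get
\begin{equation}\label{eq:volume}
N(A)=\theta\min\{|X|,n^d-|X|\}+o(n^d).
\end{equation}

Fix $0<\ep<1/10$ and $\delta>0$. Let $\rho\ge0$ be a smooth function of integral one, supported in the ball of radius $\ep$. Put $\BD_\ep=\BD$ for the torus and $\BD_\ep=[2\ep,1-2\ep]^d$ for the cube. For $y\in\BD_\ep$ define
\begin{align*}
g(y)&=n^{-d}\sum_{x\in X}\rho(x/n-y),\\
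I(y)&=n^{1-d}\sum_{x,i}\rho(x/n-y)\,\om(\{x,x+e_i\})\,|\ind_X(x+e_i)-\ind_X(x)|.
\end{align*}
Then $\int_{\BD_\ep}I\le n^{1-d}\om(\partial A)$. By \eqref{eq:translate}, $\int_{\BD_\ep}|g(y)-\ind_X(\lfloor ny\rfloor)|\,dy\le C\ep+o(1)$, with $C$ independent of $\rho$.

The gradient $\nabla g$ takes values in a bounded set depending only on $\rho$. Fix a finite $\delta$-net of this set for $|\cdot|_1$, and let $j$ be the flow of Lemma \ref{lem:flow} for one of its points. To evaluate $j$ near $ny$, extend $\om$ from the box of side $n/2$ around $\lfloor ny\rfloor$ to all of $\Z^d$ by independent edges. Since $j$ is dominated by $\om$ and has zero divergence, summation by parts gives
\begin{align*}
I(y)&\ge n^{1-d}\sum_{x,i}\rho(x/n-y)\,j_i(x)\big(\ind_X(x+e_i)-\ind_X(x)\big)\\
&=-n^{-d}\sum_{x\in X}\sum_ij_i(x-e_i)\,\partial_i\rho(x/n-y)+O(1/n)\\
&=\xi\cdot\nabla g(y)-n^{-d}\sum_{x\in X}\zeta(x)+O(1/n),
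\end{align*}
where $\zeta(x)=\sum_i(j_i(x-e_i)-\xi_i)\,\partial_i\rho(x/n-y)$.

The function $\partial_i\rho(\cdot/n-y)$ varies by $O(n^{-1/2})$ on boxes of side $\sqrt n$. So the mean ergodic theorem gives $\ev|\bar\zeta(x)|\to0$, uniformly in $x$ and $y$. Apply \eqref{eq:average} to each of the finitely many flows, and choose the one whose net point is nearest to $\nabla g(y)$. We obtain
\[
I(y)\ge\nu(\nabla g(y))-2\delta-\mathcal E_n(y),
\]
where $\mathcal E_n(y)\ge0$ does not depend on $X$ and $\sup_y\ev\,\mathcal E_n(y)\to0$.

By \eqref{eq:lambda}, after rescaling in the case of the cube, $\int_{\BD_\ep}\nu(\nabla g)\ge\theta\lambda\min_a\int_{\BD_\ep}|g-a|$. This minimum is at least $n^{-d}\min\{|X|,n^d-|X|\}-C\ep-o(1)$. Integrating over $y$ and using \eqref{eq:volume},
\[
n^{1-d}\om(\partial A)\ge\lambda n^{-d}N(A)-C(\ep+\delta)-o(1).
\]
Dividing by $n^{-d}N(A)\ge c_4$ gives $n\phi\ge\lambda-C(\ep+\delta)-o(1)$. Since $\ep$ and $\delta$ are arbitrary, the proof is complete.
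\end{proof}

\section{Appendix}

We collect the standard renormalization estimates used above, for the torus and the cube. Distances and diameters here refer to the $\ell^\infty$-norm. Let $\Lambda_r(z)=z+[-r,r]^d$; in the cube, this box is translated by the least amount that makes it fit inside.

A vertex $z$ is \emph{$L$-good} if $\Lambda_L(z)$ contains an open path of diameter at least $L$, and the configuration restricted to $\Lambda_{10dL}(z)$ has exactly one cluster of diameter at least $L$. For $p>p_c(\Z^d)$ and large $L$,
\begin{equation}\label{eq:good}
\prob(z\text{ is not $L$-good})\le e^{-cL};
\end{equation}
see \cite{PP,AP} and \cite[Section 7.4]{Grim}.

\begin{lem}\label{lem:density}
W.o.p.\ all clusters other than $\CC$ have at most $(\log n)^{3d}$ vertices, and $|\CC\cap Q|=(\theta+o(1))|Q|$ uniformly over the boxes $Q$ of side $\lceil\sqrt n\rceil$.
\end{lem}

\begin{proof}
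Take $L=\lceil\log^2n\rceil$. By \eqref{eq:good}, w.o.p.\ all vertices are $L$-good. The long paths belonging to neighboring vertices are then connected, so there is exactly one cluster of diameter at least $L$. The other clusters have at most $(2L)^d$ vertices.

The event that the cluster of $x$ has diameter at least $L$ depends only on the edges within distance $L+1$ of $x$. It has probability $\theta+o(1)$, except for vertices within that distance of the boundary of the cube, which form a negligible fraction of $Q$. Split $Q$ into $CL^d$ classes of independent events and apply Hoeffding's inequality. This gives the asserted density for the cluster of large diameter, which is therefore $\CC$.
\end{proof}

The \emph{net} consists of the vertices whose coordinates in $[0,n)$ are multiples of $L$. Two net points are adjacent if their distance is at most $3L$.

\begin{lem}\label{lem:net}
For a sufficiently large constant $L$, w.o.p.\ at least half of the points in every connected set of at least $\log^2n$ net points are $L$-good.
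\end{lem}

\begin{proof}
Both the net and the dependency graph of the events $\{z\text{ is $L$-good}\}$ have degrees bounded in terms of $d$ alone. There are thus at most $n^dC^k$ connected sets of size $k$. By \eqref{eq:good}, each of them violates the conclusion with probability at most $2^ke^{-cLk}$. Take $L$ large and sum over $k\ge\log^2n$.
\end{proof}

\end{document}
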